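\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\CP}{{\mathbb{CP}}{}^{2}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Arf}{\operatorname{Arf}}

\title[Irreducible 4-manifolds with negative $c_1^2$]
{Irreducible smooth structures on \\ 4-manifolds with negative $c_1^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $(4k+5)\CP\#(20k+33)\CPb$ and $(8k+4)\CP\#(40k+26)\CPb$ carry irreducible smooth structures for all $k\geq 1$. The first family consists of simply connected almost complex $4$-manifolds with $c_1^2=-4$. In the second, $2e+3\sigma=-2$ and $b_2^+$ is divisible by four. Irreducibility is detected by bordism invariants of instanton moduli spaces of dimensions two and three.
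\end{abstract}

\maketitle

\section{Introduction}

Our $4$-manifolds are smooth, compact and oriented. We write $e$ for the Euler characteristic, $\sigma$ for the signature, and $c_1^2$ for $2e+3\sigma$. For a simply connected $4$-manifold we also put $\chi_h=(1+b_2^+)/2$. A closed simply connected $4$-manifold is almost complex exactly when $\chi_h$ is an integer, and then $c_1^2$ is a Chern number.

\begin{defn}
A closed $4$-manifold is \emph{irreducible} if, in each of its smooth decompositions $Y_1\#Y_2$, one of the two summands is a homotopy sphere.
\end{defn}

We will prove the following theorem.

\begin{thm}\label{thm: main}
Let $k\geq 1$ be an integer.
\begin{itemize}
\item[(a)] There is an irreducible $4$-manifold $X_k$ homeomorphic to
\[(4k+5)\CP\#(20k+33)\CPb.\]
It is almost complex, with $\chi_h=2k+3$ and $c_1^2=-4$.
\item[(b)] There is an irreducible $4$-manifold $Z_k$ homeomorphic to
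\[(8k+4)\CP\#(40k+26)\CPb.\]
It has $c_1^2=-2$, and it is not almost complex with either orientation.
\end{itemize}
\end{thm}

The geography problem asks which simply connected homeomorphism types contain an irreducible $4$-manifold. Much is known at the lattice points $(\chi_h,c_1^2)$ with $c_1^2\geq 0$. Negative signature is treated in \cite{AP: odd}. Signature zero was taken up by Akhmedov and Park in \cite{AP: zero}, and Baykur \cite{baykur} has recently given examples for all odd $b_2^+\geq 3$. These manifolds, like the nonsymplectic ones of \cite{szabo}, have the Chern numbers of minimal symplectic $4$-manifolds, for which $c_1^2\geq 0$ when $b_2^+>1$ (cf.~\cite{taubes}).

Whether the half-plane $c_1^2<0$ contains any irreducible simply connected $4$-manifold is a long-standing question (cf.~\cite{FS: lectures}). The assertion that it does not is the $3/2$-conjecture, $e\geq\frac32|\sigma|$ (cf.~\cite[Chapter~10]{GS}). Theorem~\ref{thm: main} shows that this conjecture fails, even among almost complex $4$-manifolds. Irreducible $4$-manifolds with $b_2^+$ and $b_2^-$ both even and with nontrivial fundamental group can be found in \cite{BSS}.

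Sections~\ref{sec: model}--\ref{sec: Z} contain the proof. Our manifolds are sums of elliptic surfaces along $\RP^3$, an operation that goes back to Gompf \cite{gompf}. Their Donaldson and Seiberg-Witten invariants vanish. We show that certain of their instanton moduli spaces consist of an odd number of copies of $T^2$, or of $SO(3)$, and that these do not bound once their tangent bundles are taken into account. The model for this argument is Bauer's connected sum theorem \cite{bauer}; see also \cite{sasahira: spin}. Torsion invariants of instanton moduli spaces, of a cohomological kind, were studied in \cite{FS: torsion, sasahira: lens}.

\section{Model complex surfaces and their sums}
\label{sec: model}

For $n\geq 2$, let $E(n)$ be the simply connected minimal elliptic surface with $e=12n$ and no multiple fibers, and let $F$ be a regular fiber. Then $b_2^+=2n-1$, $b_2^-=10n-1$ and $w_2\equiv nF \pmod 2$. Choose the fibration to have a section and two singular fibers of type $\tilde E_8$. In these two fibers choose components $S$ and $S'$, respectively, that miss the section. They are spheres of square $-2$, and each is met transversely once by another such sphere in its fiber.

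Let $W(n)$ be the exterior of $S$, and let $W'(n)$ be the exterior of $S\cup S'$. Both are simply connected, and both contain $F$ and the section. Their boundary components are copies of $\RP^3$. Since $\RP^3$ has an orientation-reversing diffeomorphism, we can form the closed oriented $4$-manifolds
\[
X_k=W(2)\cup_{\RP^3}W'(2k)\cup_{\RP^3}W(2),\qquad Z_k=W(3)\cup_{\RP^3}W(4k).
\]
We call the exteriors \emph{pieces} and the separating hypersurfaces \emph{necks}.

\begin{lem}\label{lem: homeo}
$X_k$ and $Z_k$ have the homeomorphism types stated in Theorem~\ref{thm: main}.
\end{lem}

\begin{proof}
They are simply connected by van Kampen's theorem. The numbers $b_2^\pm$ add over the pieces, and each removed sphere lowers $b_2^-$ by one. A sphere of square $-2$ that meets $S$ once leaves in the exterior a disk of rational self-intersection $-3/2$, whose boundary generates $H_1(\RP^3;\Z)$. Two such disks on opposite sides of a neck give an integral class of square $-3$. So the intersection forms are odd, and Freedman's theorem \cite{freedman} applies.
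\end{proof}

For a closed simply connected $X$, write $H(X)=H^2(X;\Z/2)\cong H_2(X;\Z/2)$. Let $q:H(X)\to\Z/4$ send a class to the square of an integral lift, so that
\begin{equation}\label{eq: q}
q(a+b)=q(a)+q(b)+2\,a\cdot b.
\end{equation}
Each neck carries the class $\rho=[\RP^2]\in H(X)$, and $w\in H(X)$ is nonzero on that neck if and only if $w\cdot\rho=1$. The Mayer-Vietoris sequences give the following. Cohomology classes on the pieces that agree on the necks extend over $X$. The classes $\rho$ form a basis for the kernel of restriction to the pieces. A class orthogonal to every $\rho$ is a sum of mod $2$ cycles lying in the pieces. All of this also applies to $E(n)$, cut along the boundary of a tubular neighborhood $N$ of $S$. In that case $\rho=S$.

We call $w\in H(E(n))$ \emph{admissible} if $w\cdot F=1$ and $q(w)\equiv n\pmod 4$. The next observation supplies many such classes.

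\begin{lem}\label{lem: quadric}
Let $P\subset H(X)$ be an affine subspace on which $q$ has constant parity. Suppose that the intersection form has rank greater than $2c$ on the direction space of $P$. Then $q$ takes both values of that parity on every affine subspace of $P$ of codimension $c$.
\end{lem}

\begin{proof}
The direction space of such a subspace contains classes $a,b$ with $a\cdot b=1$. By (\ref{eq: q}), the second difference of $q$ in these directions is $2$.
\end{proof}

\section{Instantons and index bundles}
\label{sec: instantons}

We first state the standard results that we use. They can be found in \cite[Chapters~4 and~7]{DK}, \cite[Chapters~3--5]{donaldson: floer}, \cite{donaldson: orientation} and \cite{MMR}.

Let $W$ be simply connected, with boundary a possibly empty union of round copies of $S^3$ and $\RP^3$, and attach cylindrical ends. An \emph{instanton} is a finite energy anti-self-dual connection $A$ on an oriented Euclidean $\R^3$-bundle $V$. On each end it converges to a flat connection, which is determined by $w=w_2(V)$. If $w$ vanishes on the end, the limit is trivial and has automorphism group $\Gamma=SO(3)$. Otherwise we call the end \emph{twisted}. The limit then has holonomy $\operatorname{diag}(1,-1,-1)$, and $\Gamma=O(2)$. On forms with small exponential decay, the operator $D_A=d_A^*\oplus d_A^+$ has index
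\begin{equation}\label{eq: index}
d(A)=-2p(A)-3(1+b_2^+(W))+t.
\end{equation}
Here $p(A)$ is the Chern-Weil integral for $p_1(V)$, and $t$ is the number of twisted ends.

We give every piece a generic metric, so that all instantons are \emph{regular}, meaning that $d_A^+$ is onto. If $w\neq 0$ and $b_2^+(W)>0$, then every instanton has trivial stabilizer and $d(A)\geq 0$. If $w\neq 0$ and $b_2^+(W)=0$, then there are also reducible instantons. They have stabilizer $SO(2)$ and $d(A)\geq -1$.

Now let $X$ be closed and simply connected with $b_2^+(X)\geq 2$, and let $V$ be a bundle with $w\neq 0$ and index $0\leq d\leq 3$. Recall that $V$ is determined by $w$ and $p=p_1(V)$, and that $p\equiv q(w)\pmod 4$. Let $\B$ be the space of irreducible connections modulo gauge. It is a classifying space for the gauge group, and the operators $D_A$ define a virtual real bundle $\I$ over it. By \cite{AMR},
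\begin{equation}\label{eq: pi1}
\pi_1(\B)=1\quad\text{if } w\neq w_2(X).
\end{equation}
A metric is \emph{good} if all instantons with class $w$ and index at most $d$ are irreducible and regular. The moduli space $M\subset\B$ is then a closed $d$-manifold with $TM=\ker D_A=\I|_M$. A generic path between two good metrics gives a compact cobordism $\cW\to\B$ between their moduli spaces, and the identification on the boundary extends to a stable isomorphism $T\cW\cong\I\oplus\R$.

Suppose that $X$ is cut into pieces $W_i$ as above, joined by necks of length $T$.

\smallskip
(G1) As $T\to\infty$, any sequence of instantons with class $w$ and index at most $d$ has a subsequence converging weakly to instantons $A_i$ on the pieces, with classes $w|_{W_i}$ and
\begin{equation}\label{eq: count}
\sum_i d(A_i)+\sum_{\text{necks}}\dim\Gamma\leq d .
\end{equation}

(G2) Suppose that equality holds for every collection $(A_i)$ satisfying (\ref{eq: count}). Then the metric is good for large $T$. The instantons of index $d$ whose classes restrict to the $w|_{W_i}$ are parametrized diffeomorphically by these collections, together with identifications of the flat limits across the necks, up to isomorphism. At a twisted neck, the two components of $O(2)$ give classes that differ by $\rho$. This is because the lifts to $SU(2)$ of the holonomy and of a reflection in $O(2)$ anticommute.

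(G3) Glue a compact family of connections on the pieces that are flat far along the ends. For large $T$, its index bundle is the sum of the index bundles of the pieces and one copy of the Lie algebra $\mathfrak g$ of $\Gamma$ for each neck. The element $\xi\in\mathfrak g$ corresponds to the form $\xi\,ds$, where $s$ is the coordinate along the neck. Over a compact set where the operators on the pieces are onto, so is the glued operator, and this is an identification of kernels. If a piece carries a regular reducible instanton, the same holds after its cokernel $\mathfrak{so}(2)$ is cancelled against the corresponding line in $\mathfrak g$. On the moduli space in (G2), this description of $TM$ is homotopic to the one given by differentiating the gluing map.

\smallskip
We recall the reason for the last assertion. Moving the identification in the direction $\xi$ changes the instanton by $\xi\,d\beta$, up to an exponentially small error, where $\beta$ is a cutoff function in the middle of the neck. The harmonic representative $a$ of this variation satisfies $\langle a,\xi\,d\beta\rangle=(1+o(1))\|a\|^2>0$. So the two descriptions of the directions $\xi$ are joined by a linear homotopy.

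For the Kummer surface, the comparison in the next lemma appears in \cite{kronheimer}.

\begin{lem}\label{lem: odd}
Let $w\in H(E(n))$ be admissible. Let $W=W(n)$, or let $W=W'(n)$ and assume $w\cdot S=w\cdot S'=1$. Then the number of instantons on $W$ with class $w|_W$ and index $0$ is odd.
\end{lem}

\begin{proof}
The Donaldson series of $E(n)$ is $\exp(Q/2)\sinh^{n-2}(F)$, where $Q$ is the intersection form (cf.~\cite{KM, FS: blowdown}). By the structure theorem of \cite{KM}, the series for a class with $w\cdot F$ odd is $\pm\exp(Q/2)\cosh^{n-2}(F)$. Hence the zero-dimensional moduli space on $E(n)$, which has $p=-3n$, contains an odd number of points.

Stretch $E(n)$ along $\partial W$. If $w\cdot S=0$, then instantons on $N$ have index at least $-3$, with equality only for the trivial connection. If $w\cdot S=1$, then a reducible instanton on $N$ has odd degree $j$ on $S$, and its index is $j^2-2$ by (\ref{eq: index}). So the least index is $-1$, and it occurs once. In both cases (\ref{eq: count}) forces index $0$ on $W$ and the instanton of least index on each removed neighborhood.

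Now apply (G2). At a twisted neck the gluing parameters $O(2)/SO(2)$ give one instanton for each of the two extensions of the class over $N$. At an untwisted neck there is a single gluing. Its class is $w$ rather than $w+S$, because $q(w+S)=q(w)+2$. So the instantons that we are counting correspond bijectively to those on $E(n)$ with class $w$ and index $0$.
\end{proof}

\begin{lem}\label{lem: spin}
If $w\neq w_2(X)$ and $w\cdot w+1+b_2^+(X)$ is even, then $\I$ is orientable and has a unique spin structure for each orientation.
\end{lem}

\begin{proof}
By (\ref{eq: pi1}), it suffices to show that $w_2(\I)$ vanishes on spheres. A sphere in $\B$ gives a bundle $\V\to S^2\times X$. Write $w_2(\V)=\nu f+w$, where $f$ generates $H^2(S^2;\Z)$ and $\nu\in\{0,1\}$. Let $V_0$ be the pullback of $\V|_{S^2\times\{x_0\}}$ to $S^2\times X$. The index bundle for $V_0$ is $-(1+b_2^+)V_0$, and its $w_2$ is $(1+b_2^+)\nu$.

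The difference $\V-V_0$ is trivialized near $S^2\times\{x_0\}$. Choose a spin$^c$ structure on $X$, with first Chern class $c$, and a positive spinor that vanishes at most at $x_0$. Away from $x_0$, this spinor identifies the symbol of $d^*\oplus d^+$ with that of the negative Dirac operator. By the index theorem for real families \cite{AS}, the index bundle for $\V-V_0$ therefore underlies a complex index bundle. The degree of that bundle is $\pm\frac12\langle p_1(\V)\,c,[S^2\times X]\rangle$.

If $\tilde w$ is an integral lift of $w$, then $p_1(\V)\equiv(\nu f+\tilde w)^2\pmod 4$. So this degree is congruent to $\nu\,\tilde w\cdot c\equiv\nu\,w\cdot w\pmod 2$. Altogether $w_2(\I)$ evaluates to $(w\cdot w+1+b_2^+)\nu=0$.
\end{proof}

Next we fill in a family of gluing parameters. For $G=SO(2)$ or $SO(3)$, let
\[
D_G=G\times_{SO(2)}D^2 .
\]
This is a disk, or a disk bundle of Euler number $\pm2$ over $S^2$, and its boundary is $G$. The vertical plane bundle is trivialized along the boundary by the radial vector, so it defines a class $\tau\in KO(D_G,\partial D_G)$. If $u$ is the Thom class, then
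\begin{equation}\label{eq: tau}
w_2(\tau)\equiv u\pmod 2,\qquad p_1(\tau)=u^2 .
\end{equation}

\begin{lem}\label{lem: cap}
Glue irreducible regular instantons of index $0$ on the pieces of $X$. Let $W$ be a piece with one end, and suppose that there are $a,b\in H_2(W;\Z)$ with $a\cdot a=0$, $a\cdot b=1$ and $w\cdot a$ odd. Let the identification at that end run through one component $G$ of\/ $\Gamma$, with all other data fixed. Then this family of connections extends over $D_G$, and\/ $\I$, trivialized along $\partial D_G$ by {\rm (G3)}, represents $\chi_h(W)\,\tau$.
\end{lem}

\begin{proof}
Let $A$ be the instanton on $W$, cut off to be flat far along the end. We first extend a parallel unit section of $V$ from the end to all of $W$. Since $H^3(W,\partial W;\Z)\cong H_1(W;\Z)=0$, it extends over the complement of a point. Let $\xi$ be the Euler class of its orthogonal plane bundle. The remaining obstruction lies in $\pi_3(S^2)=\Z$ and equals $\pm(\xi^2-p(A))/4$. By changing the section we may add to $\xi$ twice the dual of any class in $H_2(W;\Z)$. Adding a multiple of $2b$ makes $\xi\cdot a=1$. Adding $2ja$ then changes $\xi^2$ by $4j$, so we can remove the obstruction.

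Thus $V|_W=\R\oplus L$, and $SO(2)$ acts by gauge transformations $h_\theta$ that rotate $L$. Choose a connection $A_0$ that preserves the splitting and agrees with $A$ far along the end. For $z=re^{i\theta}\in D^2$, put
\[
A_z=h_\theta\cdot\big(A_0+r(A-A_0)\big).
\]
This family is $SO(2)$-equivariant. Gluing it to the fixed connection on the rest of $X$ therefore gives a family over $D_G$ that extends the given one.

The operator $D_{A_z}$ is invertible when $|z|=1$, so the family on $W$ has an index in $KO_{SO(2)}(D^2,S^1)$. Restriction to the origin embeds this group in $RO(SO(2))$, because $KO^{-1}_{SO(2)}(D^2)\to KO^{-1}_{SO(2)}(S^1)=KO^{-1}(\mathrm{pt})$ is onto. At the origin the summand $\R$ contributes $-(1+b_2^+(W))=-2\chi_h(W)$ trivial representations. The total index is zero, so $L$ contributes $\chi_h(W)$ copies of the standard representation $\C$. The index is therefore $\chi_h(W)(\C-\R^2)$, which induces $\chi_h(W)\tau$ on $D_G$.

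Finally, we identify $\mathfrak g$ using the flat limit on the other side of the neck. Then all the other summands in (G3) are constant over $D_G$.
\end{proof}

\section{Irreducible $(4k+5)\CP\#(20k+33)\CPb$}
\label{sec: X}

In this section $X=X_k$ and $d=2$, so $p=-6k-10$ by (\ref{eq: index}). Let $w\neq 0,w_2(X)$ satisfy $q(w)\equiv p\pmod 4$. Both $w\cdot w$ and $1+b_2^+(X)$ are even. By Lemma~\ref{lem: spin}, the moduli spaces and the cobordisms between them inherit spin structures from $\I$. Hence
\[
\Arf(w)=[M]\in\Omega_2^{\rm spin}\cong\Z/2
\]
does not depend on the good metric. The nonzero element of this group is represented by the torus with the spin structure of its translation-invariant framing.

\begin{lem}\label{lem: vanish}
If $X=Y_1\#Y_2$ and $w$ is nonzero on both summands, then $\Arf(w)=0$.
\end{lem}

\begin{proof}
Stretch the separating $3$-sphere. Then (\ref{eq: count}) reads $d(A_1)+d(A_2)\leq-1$. If both summands have $b_2^+>0$, then $M$ is empty. Otherwise exactly one summand is negative definite. It must carry a reducible instanton of index $-1$, and the other summand carries an irreducible instanton of index $0$. By (G2), $M$ is then a union of spheres $SO(3)/SO(2)$.
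\end{proof}

Let $\rho_1,\rho_2$ be the classes of the two necks of $X$. For each of the three pieces $W_i$, let $\cS_i$ be the set of admissible classes on the corresponding elliptic surface that are odd on each removed sphere. It is nonempty by Lemma~\ref{lem: quadric}. Let $\cS\subset H(X)$ consist of the classes that agree on each $W_i$ with a member of $\cS_i$. Then $\cS$ is nonempty and is preserved by adding $\rho_1$ or $\rho_2$. Every $w\in\cS$ has $w\cdot\rho_1=w\cdot\rho_2=1$. Since $w$ is odd on a fiber, which has square zero, it is neither $0$ nor $w_2(X)$.

\begin{lem}\label{lem: arf}
Every $w\in\cS$ satisfies $q(w)\equiv p\pmod 4$ and $\Arf(w)=1$.
\end{lem}

\begin{proof}
Stretch both necks. They are twisted, so (\ref{eq: count}) forces all three indices to be zero. By Lemma~\ref{lem: odd}, there are an odd number of such triples of instantons. For each triple, exactly one of the four components of $O(2)\times O(2)$ gives the class $w$. In particular there is a bundle with class $w$ and index $2$, and $M$ is a union of an odd number of tori $SO(2)\times SO(2)$.

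By (G3), the translation-invariant framing of such a torus is the trivialization of $\I$ by $\mathfrak{so}(2)\oplus\mathfrak{so}(2)$. Apply Lemma~\ref{lem: cap} to each of the two outer pieces $W(2)$, taking $a$ to be the fiber and $b$ the section. Each of the two circle factors then bounds a disk in $\B$ on which the relative class of $\I$ is $2\tau$. Since $w_2(2\tau)=0$, the trivialization extends stably over both disks. So the spin structure that $\I$ induces on the torus is that of the invariant framing, and every torus contributes $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}{\rm (a)}]
Suppose that $X=Y_1\#Y_2$, and write $H(X)=H_1\oplus H_2$ for the resulting orthogonal splitting. By Lemmas~\ref{lem: vanish} and~\ref{lem: arf}, we have $\cS\subset H_1\cup H_2$.

The set $\cS$ contains at least two pairs $\{w,w+\rho_1\}$. If the members of a pair lie in different summands, then they are the two components of $\rho_1$, and this happens for at most one pair. So some pair lies in a single summand, say $H_1$, and then $\rho_1\in H_1$. As $w\cdot\rho_1=1$ on $\cS$, it follows that $\cS\subset H_1$.

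Thus every $v\in H_2$ is orthogonal to $\cS$, and hence to $\rho_1$ and $\rho_2$. Write $v=\sum v_i$ with $v_i$ a mod $2$ cycle in $W_i$. The members of the three sets $\cS_i$ can be chosen independently, so $v_i$ has constant pairing with $\cS_i$.

Let $R_i$ be the span of the fiber and the removed spheres in the $i$th elliptic surface. It is totally isotropic. The set $\cS_i$ is a level set of $q$ in a coset of $R_i^\perp$, and the intersection form has rank at least $16$ on $R_i^\perp$. By Lemma~\ref{lem: quadric}, $\cS_i$ meets every affine hyperplane in this coset. Hence $v_i$ is orthogonal to $R_i^\perp$, that is, $v_i\in R_i$.

It follows that the intersection form vanishes on $H_2$. It is also nondegenerate there, so $H_2=0$ and $Y_2$ is a homotopy sphere.
\end{proof}

\section{Irreducible $(8k+4)\CP\#(40k+26)\CPb$}
\label{sec: Z}

In this section $X=Z_k$ and $d=3$. Put $b=b_2^+(X)=8k+4$. Then $p=-3-3b/2$ is congruent to $3$ modulo $4$. Let $w\neq 0,w_2(X)$ satisfy $q(w)=3$. Lemma~\ref{lem: spin} again shows that $\I$ is spin. Since $\Omega_3^{\rm spin}=0$, we now use the Pontryagin class of $\I$.

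\begin{lem}\label{lem: p1}
Let $K\to\B$ be a map from a closed oriented $4$-manifold. Let $\V\to K\times X$ be the corresponding bundle, and let $x=w_2(\V|_{K\times\{x_0\}})$. If $x\cdot x=0$ in $\Z/2$, then $\langle p_1(\I),[K]\rangle$ is divisible by $8$.
\end{lem}

\begin{proof}
The hypothesis and the conclusion are invariant under oriented bordism. By (\ref{eq: pi1}) and surgery, we may assume that $K$ is connected and simply connected. The K\"unneth components of $p_1(\V)$ are $\alpha\in H^4(K)=\Z$, a class $\gamma\in H^2(K)\otimes H^2(X)$, and $p\in H^4(X)=\Z$. The families index theorem gives
\[
\operatorname{ch}(\I\otimes\C)=-\int_X\Big(3+p_1(\V)+\tfrac1{12}p_1(\V)^2\Big)\Big(2+(1+b)\,\omega\Big),
\]
where $\omega$ is the positive generator of $H^4(X)$. In degree four this says
\[
\langle p_1(\I),[K]\rangle=-\tfrac16(2p\alpha+\gamma^2)-(1+b)\alpha=-\tfrac12 b\alpha-\tfrac16\gamma^2 .
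\]
For integral lifts $\tilde x$ and $\tilde w$ we have $p_1(\V)\equiv(\tilde x+\tilde w)^2\pmod 4$. Thus $\alpha\equiv\tilde x^2$ and $\gamma\equiv2\tilde x\tilde w$ modulo $4$. It follows that $\alpha$ is even and that $\gamma^2/2\equiv2\alpha p\pmod 8$. Therefore
\[
3\langle p_1(\I),[K]\rangle\equiv-2\alpha\big(\tfrac34b+p\big)\pmod 8 .
\]
Both $3b/4$ and $p$ are odd, so the right side is divisible by $8$.
\end{proof}

Let $\rho$ be the class of the neck of $X$, and let $F_1$ and $F_2$ be the fibers in $W(3)$ and $W(4k)$. These three classes span a totally isotropic subspace $R\subset H(X)$ of dimension three. Put
\[
P=\{w \mid w\cdot\rho=0,\ w\cdot F_1=w\cdot F_2=1\},\qquad \cS=\{w\in P \mid q(w)=3\}.
\]
A class $w\in P$ is a sum $w'+w''$ of mod $2$ cycles in the two pieces, which we also regard as classes in $E(3)$ and $E(4k)$. This expression is unique up to adding $S$ to both terms, and $q(w)=q(w')+q(w'')$. Here $q(w')$ is odd, because $F_1$ is characteristic in $E(3)$, and $q(w'')$ is even. So $q$ is odd on $P$. Adding $S$ changes each of $q(w')$ and $q(w'')$ by $2$. Hence each $w\in\cS$ has exactly one expression in which $w'$ and $w''$ are both admissible.

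\begin{lem}\label{lem: split}
Suppose that $X=Y_1\#Y_2$ with $b_2(Y_1)\geq b_2(Y_2)$. Let $w\in\cS$ have nonzero restrictions $v_1$ and $v_2$ to the summands, with $v_1\neq w_2(Y_1)$. If $b_2^+(Y_1)=0$, assume also that $v_2\neq w_2(Y_2)$. Then $\chi_h(Y_2)$ is an integer, $\chi_h(Y_2)\geq3$, and $q(v_2)\equiv\chi_h(Y_2)\pmod 4$.
\end{lem}

\begin{proof}
We compare two good metrics and fill in every component of their moduli spaces.

For the first metric, stretch the $\RP^3$. This neck is untwisted, so (\ref{eq: count}) forces both indices to be zero. By Lemma~\ref{lem: odd}, its proof, and (G2), the moduli space consists of an odd number of copies of $SO(3)$. Fill in each one with $D_{SO(3)}$ by applying Lemma~\ref{lem: cap} to $W(3)$.

For the second metric, stretch the separating $3$-sphere. There are two cases.

Suppose first that both summands have $b_2^+>0$. Then both indices are again zero, and the moduli space is a possibly empty union of copies of $SO(3)$. The form of $Y_1$ is indefinite, since $b_2(Y_1)\geq b_2(X)/2>b$. By the classification of indefinite unimodular forms, its primitive classes of square zero span $w_2(Y_1)^\perp$ modulo $2$. As $v_1\neq0,w_2(Y_1)$, it is odd on one of them. So we can fill in each component by applying Lemma~\ref{lem: cap} to the punctured $Y_1$.

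Suppose next that one summand is negative definite, and call the other one $Y$. By (\ref{eq: index}) both indices are odd. So the index is $1$ on $Y$ and $-1$ on the definite summand, where the instanton is reducible. Each component of the moduli space is then a bundle with fiber $SO(3)/SO(2)$ over a circle of instantons on $Y$. By (\ref{eq: pi1}) applied to $Y$, this circle bounds a disk of connections. Gluing that disk to the reducible instanton fills in the component with $D^2\times S^2$.

Attach all these fillings to the cobordism $\cW$ between the two moduli spaces. We obtain a closed $4$-manifold $K\to\B$, which is orientable because $\I$ is. The virtual bundle $\I+\R-TK$ is trivialized over $\cW$, so it is a sum of relative classes on the fillings. We compute them.

Consider the $j$th copy of $D_{SO(3)}$, and let $\chi_j$ be the value of $\chi_h$ on the piece used to construct it. The framing of $SO(3)$ in Lemma~\ref{lem: cap} is invariant under the $SO(2)$ action. It is therefore pulled back from a trivialization of $TS^2\oplus\R$ over $S^2=SO(3)/SO(2)$. The tangent bundle of $D_{SO(3)}$ is the sum of the pullback of $TS^2$ and the vertical plane bundle. Relative to this framing and the normal vector, it thus represents $\tau$. By Lemma~\ref{lem: cap}, this filling contributes $(\chi_j-1)\tau$.

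On a copy of $D^2\times S^2$, (G3) gives $\I=\I_Y+TS^2$, where $\I_Y$ is the index bundle of $Y$. On the boundary this agrees with the splitting of the tangent bundle. So the contribution is pulled back from $(D^2,S^1)$. Its $p_1$ is zero, and its $w_2$ is a multiple of the class dual to $\{0\}\times S^2$.

Let $u_j$ be dual to the zero section of the $j$th disk bundle, so that $u_j^2=\pm2$. By (\ref{eq: tau}) and the signature theorem,
\begin{equation}\label{eq: defect}
\langle p_1(\I),[K]\rangle=3\sigma(K)+\sum_j(\chi_j-1)u_j^2 .
\end{equation}
Since $\I$ is spin, $w_2(K)$ is dual to the union of the zero sections with $\chi_j$ even and some of the square zero spheres $\{0\}\times S^2$. The signature is congruent modulo $8$ to the square of a characteristic class, so
\[
\sigma(K)\equiv\sum_{\chi_j\text{ even}}u_j^2\pmod 8 .
\]
Over each of these spheres the family of bundles is constant on one side of the neck. Hence the class $x$ of Lemma~\ref{lem: p1} vanishes on them, and $x\cdot x=x\cdot w_2(K)=0$. Lemma~\ref{lem: p1} and (\ref{eq: defect}) now give
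\[
\sum_{\chi_j\text{ even}}(\chi_j+2)u_j^2+\sum_{\chi_j\text{ odd}}(\chi_j-1)u_j^2\equiv0\pmod 8 .
\]
In other words, the number of $j$ with $\chi_j\equiv0$ or $3\pmod 4$ is even.

The first metric contributes an odd number of fillings, all with $\chi_j=3$. So the second metric contributes at least one copy of $SO(3)$, and $\chi_h(Y_1)\equiv0$ or $3\pmod 4$. Since $\chi_h(Y_1)+\chi_h(Y_2)=4k+3$, the positive number $\chi_h(Y_2)$ is an integer congruent to $3$ or $0$. Finally, $Y_2$ carries an instanton with class $v_2$ and index $0$. By (\ref{eq: index}), $q(v_2)\equiv-3\chi_h(Y_2)\equiv\chi_h(Y_2)\pmod 4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}{\rm (b)}]
Suppose that $X=Y_1\#Y_2$ with $b_2(Y_1)\geq b_2(Y_2)>0$, and write $H(X)=H_1\oplus H_2$. Note that $\dim H_1\geq39$. Let $P_2$ be the projection of $P$ to $H_2$. Its direction space $U$ is the orthogonal complement of $R\cap H_2$ in $H_2$. Since $R$ is totally isotropic, $\dim U\geq b_2(Y_2)/2>0$.

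The fiber of $P$ over any $v_2\in P_2$ is an affine subspace of $H_1$ of codimension at most three. By Lemma~\ref{lem: quadric} with $c=2$, it contains at least four points of $\cS$. So every $v_2\in P_2$ is the restriction of some $w\in\cS$ with $v_1\neq0,w_2(Y_1)$.

Choose $v_2\in P_2$ nonzero. If $b_2^+(Y_1)=0$, then $\dim U\geq 6$, and we may also take $v_2\neq w_2(Y_2)$. Lemma~\ref{lem: split} shows that $b_2^+(Y_2)$ is odd and at least $5$. Hence $b_2^+(Y_1)>0$ and $\dim U\geq3$. We can now apply Lemma~\ref{lem: split} to every nonzero $v_2\in P_2$, and we find that $q$ is constant on $P_2\setminus\{0\}$.

By (\ref{eq: q}), the third differences of $q$ vanish. As $\dim U\geq3$, it follows that $q$ is constant on all of $P_2$. Its second differences then show that $U$ is totally isotropic, so $U\subset R\cap H_2$. Comparing dimensions gives $U=R$. In particular $F_1\in U\subset H_2$, and so $v_2\cdot F_1=1$ for every $v_2\in P_2$. But then $q(v_2+F_1)=q(v_2)+2$, which is a contradiction. Together with Lemma~\ref{lem: homeo}, this proves the theorem.
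\end{proof}

\begin{rmk}
Each of $X_k$ and $Z_k$ is split by a hypersurface of positive scalar curvature into two parts with $b_2^+>0$ and $b_2^->0$. Their Seiberg-Witten invariants therefore vanish for both orientations, and none of them is symplectic. The manifold $X_k$ is homeomorphic to the elliptic surface $E(2k+3)$ blown up four times, yet it contains no smoothly embedded sphere of square $-1$.
\end{rmk}

\begin{rmk}
Our invariants take values in $\Z/2$ and depend only on a class in $H(X)$. They cannot distinguish infinitely many smooth structures on one homeomorphism type, so we do not obtain infinite families of the kind considered in \cite{AP: zero, baykur}. We also do not know whether $c_1^2$ is bounded below among irreducible simply connected $4$-manifolds, or whether $2k(S^2\times S^2)$ and $2k(\CP\#\CPb)$ have irreducible smooth structures.
\end{rmk}

\end{document}
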